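\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Standing notations}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Isom}{Isom}

\title{Arithmetic Lifting for Finite Groups of Lie Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $K$ be a field of characteristic $p>0$. We solve three problems of
inverse Galois theory over $K$ for the finite simple groups of Lie type in
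characteristic $p$: the Beckmann--Black problem, the regular split embedding
problem of D\`ebes and Deschamps, and the Grunwald problem.
Theorem 1. If $G$ is such a simple group, or a perfect central extension of
one, then every $G$-Galois algebra over $K$ is a specialization of a regular
$G$-Galois extension of $K(t)$.
Theorem 2. A split embedding problem over $K$ has a regular solution if its
kernel is a direct product of such simple groups.
Theorem 3. Let $K$ be a global field. An embedding problem over $K$, split or
not, is properly solvable if each composition factor of its kernel is such a
simple group or has order $p$. Moreover, local solutions may be prescribed at
any finite set of places.
Theorems 1 and 2 need no hypothesis on $K$ besides its characteristic.
\end{abstract}

\section{Introduction}

Let $K$ be a field and $G$ a finite group. A $G$-Galois extension $M$ of the
rational function field $K(t)$ is regular if $K$ is algebraically closed in
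$M$. When $M$ is unramified at $t=0$, its fibre there is a $G$-Galois algebra
over $K$, the specialization of $M$ at $0$. Beckmann asked which Galois
extensions are obtained in this way \cite{Be}, and Black proposed that all of
them are \cite{Bl}.

\begin{conj}[Beckmann and Black]\label{c1.1}
Every $G$-Galois extension of $K$ is the specialization at $0$ of a regular
$G$-Galois extension of $K(t)$.
\end{conj}

There is a companion conjecture for embedding problems. Write $\Gamma_K$ for
the absolute Galois group of $K$.

\begin{defn}\label{d1.2}
An embedding problem over $K$ consists of a surjection $\pi:G\to Q$ of finite
groups and a surjection $\varphi:\Gamma_K\to Q$. Thus $Q=\Gal(L/K)$ for some
field $L$. The kernel of the problem is $N=\ker\pi$, and the problem is split
if $\pi$ has a homomorphic section. A weak solution is a homomorphism
$\psi:\Gamma_K\to G$ with $\pi\psi=\varphi$. It is a proper solution if it is
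surjective. A regular solution is a $G$-Galois extension $M$ of $K(t)$ which
contains $L$, in which $L$ is algebraically closed, and for which the
restriction map $G\to\Gal(L/K)$ is $\pi$.
\end{defn}

\begin{conj}[D\`ebes and Deschamps \cite{DD}]\label{c1.3}
Every split embedding problem over $K$ has a regular solution.
\end{conj}

When $K$ is a global field one has also the Grunwald problem. It asks for a
$G$-Galois extension of $K$ with given completions at finitely many places.

Both conjectures are known over large fields, such as henselian or pseudo
algebraically closed fields. The first was proved there by Colliot-Th\'el\`ene
\cite{CT} and Moret-Bailly \cite{MB}, the second by Pop \cite{Po}. Over other
fields one has had to proceed group by group. Conjecture \ref{c1.1} is known,
for example, for abelian and symmetric groups and for groups with a generic
Galois extension \cite{Be,Bl,De}. In characteristic zero it follows for the
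alternating groups from Mestre's construction \cite{Me}. Conjecture \ref{c1.3}
is known for abelian kernels, and for products of those simple groups for which
a GAR-realization has been found \cite[Chapter IV]{MM}. The Grunwald problem is
solvable when a generic extension exists \cite{Sa}. For solvable groups over
number fields, see Neukirch \cite{Ne} and Harpaz and Wittenberg \cite{HW}.

We are concerned with the following groups.

\begin{defn}\label{d1.4}
Let $\bG$ be a simple simply connected algebraic group over
$\overline{\FF}_p$, and let $\sigma$ be an endomorphism of $\bG$ some power of
which is a Frobenius endomorphism. We write $\Lie(p)$ for the class of
non-abelian simple groups of the form $\bG^\sigma/Z(\bG^\sigma)$. The twisted
groups, among them those of Suzuki and Ree, are included. We do not adjoin the
derived groups of $B_2(2)$, $G_2(2)$, ${}^2F_4(2)$ and ${}^2G_2(3)$.
\end{defn}

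It has long been known that Lang's covering $x\mapsto x\sigma(x)^{-1}$ of $\bG$
produces Galois extensions with these groups in characteristic $p$. Nori used
it to realize $\bG(\FF_q)$ by an unramified covering of the affine line
\cite{No}. Matzat developed the method in terms of Frobenius modules \cite{Ma}.
Chen, Ferrara and Mazurowski used it to construct generic extensions for certain
groups of rational points \cite{CFM}. These are the works closest to ours.
However, a $\bG^\sigma$-Galois algebra is a fibre of Lang's covering only if
the $\bG$-torsor which it induces is trivial. For most of the simple groups,
this covering therefore does not reach all Galois algebras.

\medskip
Let $\operatorname{char}K=p$. We will prove Conjecture \ref{c1.1} for all
groups in $\Lie(p)$, for their perfect central extensions, and for the group
$H(\FF_q)$ of any connected linear algebraic group $H$ over a finite field of
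characteristic $p$ (Theorem \ref{t5.1}). We will prove Conjecture \ref{c1.3}
whenever the kernel, modulo a normal $p$-subgroup, is a product of groups in
$\Lie(p)$ (Theorem \ref{t5.2}). There is no restriction on the type, the rank
or the size of the finite field, and $K$ need not contain that finite field.

For global fields we obtain more. If every composition factor of the kernel
lies in $\Lie(p)$ or has order $p$, then the embedding problem has a proper
solution even if it does not split, and one may impose arbitrary local
solutions at finitely many places (Theorem \ref{t6.4}). In particular, every
Grunwald problem for such a group is solvable.

These results do not settle the two conjectures for all groups. Our method says
nothing in characteristic zero, nor about groups of Lie type whose
characteristic differs from that of $K$.

\medskip
The main point is that Lang's covering can be set up over $\FF_p$ so that the
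whole automorphism group of the finite simple group acts on it algebraically,
field automorphisms and exceptional graph automorphisms included. It can then
be twisted by any Galois action. Twisting is the device by which D\`ebes
\cite{De} and Colliot-Th\'el\`ene \cite{CT} turn a prescribed fibre into a
rational point. The base of our twisted covering is a reductive group, which
may fail to be rational. But a resolution of its generic torus gives it a
rational parametrization with geometrically integral generic fibre, and that is
sufficient.

The equivariant coverings are constructed in Section 2. Section 3 contains
three lemmas on lifting, and Section 4 the lifting theorem. Its consequences
for the two conjectures are drawn in Section 5. Global fields are treated in
Section 6.

\begin{notation}
From now on all fields have characteristic $p>0$, and $K^s$ is a separable
closure of $K$. Homomorphisms and cochains of profinite groups are continuous.
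We identify $G$-Galois algebras over $K$ with right $G$-torsors, and their
isomorphism classes with conjugacy classes of homomorphisms
$\psi:\Gamma_K\to G$. If $G$ acts on a variety or a group $X$, then $X_\psi$ is
the twisted $K$-form of $X$. See \cite[Chapter I, \S5]{Se} for twisting. A
group acts on its normal subgroups by conjugation. The largest normal
$p$-subgroup of $G$ is denoted by $O_p(G)$.
\end{notation}

\section{Lang presentations}

\begin{theorem}[Lang and Steinberg {\cite[Theorem 10.1]{St2}}]\label{t2.1}
Let $H$ be a connected linear algebraic group over an algebraically closed
field, and $F$ a surjective endomorphism of $H$ whose group $H^F$ of fixed
points is finite. Then the map $x\mapsto xF(x)^{-1}$ is surjective.
\end{theorem}

The fibres of this map are the cosets $xH^F$. If the differential $dF$ is
nilpotent, then $1-dF$ is invertible and the map is \'etale. In that case it is
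a right $H^F$-torsor.

\begin{defn}\label{d2.2}
Let $N$ be a normal subgroup of a finite group $G$. A Lang presentation of
$(G,N)$ consists of

(i) a connected reductive group $H$ over $\FF_p$;

(ii) a surjective $\FF_p$-endomorphism $F$ of $H$ such that $dF$ is nilpotent
and all geometric fixed points of $F$ lie in $H(\FF_p)$;

(iii) a subgroup $C\subset H^F$ which is central in $H$, and an isomorphism
$N\simeq H^F/C$;

(iv) an action of $G$ on $H$ by $\FF_p$-automorphisms which commute with $F$,
preserve $C$, and induce on $N$ the action by conjugation.
\end{defn}

Given such a presentation, put $\overline H=H/C$. Since $xF(x)^{-1}$ depends
only on $xC$, we obtain a $G$-equivariant right $N$-torsor
\begin{equation}\label{eq1}
\lambda:\overline H\longrightarrow H,\qquad \lambda(xC)=xF(x)^{-1}.
\end{equation}
Its total space is geometrically connected, and $\lambda(1)=1$.

\begin{example}\label{e2.3}
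Let $H_0$ be a connected reductive group over $\FF_q$, where $q$ is a power of
$p$. Let $C\subset H_0(\FF_q)$ be a subgroup central in $H_0$, and put
$G=H_0(\FF_q)/C$. Take for $H$ the Weil restriction of $H_0$ to $\FF_p$, take
for $F$ its Frobenius endomorphism, and let $G$ act by conjugation. This is a
Lang presentation of $(G,G)$.
\end{example}

To deal with outer automorphisms we need the structure of $\Aut(S)$ for
$S\in\Lie(p)$. Let $\bG$ be simple and simply connected. Give it the split
$\FF_p$-structure and a pinning. Let $\phi$ be its Frobenius endomorphism and
$\Delta$ its group of pinned graph automorphisms. For the types $B_2$ and $F_4$
with $p=2$, and $G_2$ with $p=3$, let $\tau$ be the exceptional isogeny with
$\tau^2=\phi$, and put $e=2$. In all other cases put $\tau=\phi$ and $e=1$. The
map $\tau$ is defined over $\FF_p$, commutes with $\Delta$, and is bijective on
$\overline{\FF}_p$-points.

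By the centre $Z(\bG)$ we always mean the reduced centre, a finite group of
order prime to $p$. The same convention applies to other semisimple groups.

\begin{theorem}[Steinberg \cite{St1,St2}; see {\cite[Sections 2.2, 2.5, 6.1]{GLS}}]\label{t2.4}
Let $S\in\Lie(p)$. Then $S\simeq\bG^\sigma/Z(\bG)^\sigma$ with
$\sigma=\gamma\tau^f$ for some $\gamma\in\Delta$ and $f\ge1$. Moreover,

{\rm (i)} $\Aut(S)=(\bG/Z(\bG))^\sigma\rtimes\Phi$, where the first factor acts
by conjugation,
$\Phi=(\Delta_\gamma\times\langle\tau\rangle)/\langle\gamma\tau^f\rangle$, and
$\Delta_\gamma$ is the centralizer of $\gamma$ in $\Delta$;

{\rm (ii)} if $G$ is a perfect central extension of $S$, then
$G/O_p(G)\simeq\bG^\sigma/C$ for a subgroup $C\subset Z(\bG)^\sigma$.
\end{theorem}

Since $\tau$ is not an automorphism of the algebraic group $\bG$, we cannot
twist $\bG$ by $\Phi$. We therefore replace $\bG$ by a product of copies of
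itself, on which $\tau$ is imitated by a shift.

\begin{lemma}\label{l2.5}
Let $N$ be a direct product of groups in $\Lie(p)$. Then $(\Aut(N),N)$ has a
Lang presentation in which $H$ is semisimple and simply connected and $C=Z^F$,
where $Z=Z(H)$. Furthermore $(H/Z)^F\subset(H/Z)(\FF_p)$, and
\begin{equation}\label{eq2}
\Aut(N)=(H/Z)^F\rtimes\Phi
\end{equation}
for a subgroup $\Phi$, the first factor acting on $H$ by conjugation.
\end{lemma}

\begin{proof}
Step 1. Suppose that $N=S$ is simple, and use the notation of Theorem
\ref{t2.4}. Over $\overline{\FF}_p$ define
\[
H=\{(x_i)_{i\in\ZZ}: x_i\in\bG,\ x_{i+f}=\gamma^{-1}(x_i)\}\simeq\bG^f .
\]
Let $\tau$, $\phi$ and $\Delta_\gamma$ act on $H$ coordinatewise, and let $u$
be the automorphism $u(x)_i=x_{i+1}$. It commutes with $\tau$ and
$\Delta_\gamma$, and $\gamma u^f=1$. Put $F=u^{-1}\tau$, so that
$F(x)_i=\tau(x_{i-1})$.

A point $x$ is fixed by $F$ exactly when $x_i=\tau^i(x_0)$ for all $i$. The
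condition defining $H$ then reads $\gamma\tau^f(x_0)=x_0$. Hence $x\mapsto x_0$
gives isomorphisms
\[
H^F\simeq\bG^\sigma,\qquad Z^F\simeq Z(\bG)^\sigma,\qquad
(H/Z)^F\simeq(\bG/Z(\bG))^\sigma .
\]
They commute with $\Delta_\gamma$. They carry $u$ to $\tau$, because
$u(x)_0=x_1=\tau(x_0)$.

As $\gamma u^f=1$, the group $\Phi$ of Theorem \ref{t2.4} acts on $H$ if we let
the class of $\tau$ act as $u$. Together with conjugation by $(H/Z)^F$, this
gives an action of $\Aut(S)$ by automorphisms of the algebraic group $H$. The
action commutes with $F$ and induces the natural action on $H^F/Z^F\simeq S$.

\medskip
Step 2. We have $F^e=u^{-e}\phi$, and $u$ is an automorphism of finite order of
the split $\FF_p$-form of $H$. Therefore $F^e$ is the Frobenius endomorphism of
a twisted $\FF_p$-form of $H$. Equip $H$ with this structure. A morphism which
commutes with the Frobenius endomorphism is defined over $\FF_p$. This applies
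to $F$ and to the elements of $\Aut(S)$. The fixed points of $F$, in $H$ and in
$H/Z$, are fixed by $F^e$ and hence are $\FF_p$-rational. Finally $(dF)^e=0$.

\medskip
Step 3. In general write $N=\prod_jS_j^{m_j}$ with pairwise non-isomorphic
$S_j$. Then $\Aut(N)=\prod_j\Aut(S_j)\wr\mathfrak S_{m_j}$. Take the product of
the corresponding presentations, and let the symmetric groups permute the
factors. Formula \eqref{eq2} holds with
$\Phi=\prod_j\Phi_j\wr\mathfrak S_{m_j}$.
\end{proof}

\begin{example}\label{e2.6}
Let $G=\bG^\sigma/C$ as in Theorem \ref{t2.4}(ii). The pair $(H,F)$ just
constructed, together with $C$ and the action of $G$ by conjugation, is a Lang
presentation of $(G,G)$. Here too $H$ is simply connected.
\end{example}

\section{Criteria for lifting}

Let $U$ be a geometrically connected $K$-variety. A $G$-torsor $Y\to U$ is
given by a homomorphism $\Psi:\pi_1(U)\to G$. The image of $\pi_1(U_{K^s})$ is
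the geometric monodromy group of $Y$. Its order is the degree of each connected
component of $Y_{K^s}$.

\begin{defn}\label{d3.1}
Let $N$ be a normal subgroup of $G$ and $E$ a $G$-torsor over $K$. We say that
$E$ lifts along $N$ if there are an open subset $U\subset\Af^n_K$ for some
$n\ge1$, a point $u\in U(K)$, and a $G$-torsor $Y\to U$ such that
$Y_u\simeq E$ and the geometric monodromy group of $Y$ is $N$.
\end{defn}

\begin{lemma}\label{l3.2}
If $E$ lifts along $N$, then one may take $n=1$ and $u=0$.
\end{lemma}

\begin{proof}
After a translation, $u=0$. The finite \'etale $U$-scheme
$\Isom_G(E\times U,Y)$ has a $K$-point above $0$, and it becomes isomorphic to
$Y$ over $K^s$. Let $W$ be the connected component containing that point. A
connected $K$-variety with a rational point is geometrically connected. Hence
$W\to U$ has degree $|N|$, and $W_{K(t)}$ is irreducible.

For $\epsilon\in\{\pm1\}^n$ consider the birational automorphism
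\[
j_\epsilon(w_1,\ldots,w_n)=(tw_1^{\epsilon_1},\ldots,tw_n^{\epsilon_n})
\]
of $\Af^n_{K(t)}$. The field $K(t)$ is Hilbertian for every $K$
\cite[Theorem 13.4.2]{FJ}. So there is $w\in(K(t)^\times)^n$ such that, for all
$2^n$ values of $\epsilon$, the point $j_\epsilon(w)$ lies in $U$ and the fibre
of $W$ above it is connected. Choose $\epsilon$ so that no $w_i^{\epsilon_i}$
has a pole at $t=0$. Then $j_\epsilon(w)$ defines a morphism $a:U'\to U$ on a
neighbourhood $U'$ of $0$ in $\Af^1_K$, with $a(0)=0$.

The covering $a^*W$ is connected and has a $K$-point, so it is geometrically
connected. Thus the geometric monodromy group of $a^*Y$ is a subgroup of $N$ of
order $|N|$. The fibre of $a^*Y$ at $0$ is $E$.
\end{proof}

\begin{theorem}[Chevalley and Grothendieck {\cite[Expos\'e XIV, \S6]{SGA}}]\label{t3.3}
Let $H$ be a connected reductive group over $K$. The function field $K'$ of the
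variety of maximal tori of $H$ is purely transcendental over $K$. If $T$ is the
generic maximal torus, defined over $K'$, then the natural map $T\to H$
identifies $K(H)$ with $K'(T)$.
\end{theorem}

The usual proof that reductive groups are unirational gives the following
sharper statement.

\begin{lemma}\label{l3.4}
Let $H$ be a connected reductive group over $K$. There are an open subset $U$
of an affine space over $K$, a point $u\in U(K)$, and a dominant morphism
$f:U\to H$ with geometrically integral generic fibre such that $f(u)=1$.
\end{lemma}

\begin{proof}
Let $T$ be a torus over any field. Map a permutation lattice onto its
cocharacter lattice. We obtain a surjection $R\to T$ whose kernel is a torus,
where $R$ is a product of Weil restrictions of $\mathbb G_m$. Thus $R$ is open
in an affine space. The generic fibre of $R\to T$ is a torsor under a torus,
and so it is geometrically integral.

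Suppose that $K$ is infinite, and apply this to the generic torus $T$ of
Theorem \ref{t3.3}. The field $K'(R)$ is purely transcendental over $K$ and is
a regular extension of $K'(T)=K(H)$. This gives $U$ and $f$. Choose any
$u\in U(K)$ and replace $f$ by $f(u)^{-1}f$.

If $K$ is finite, then $H$ is quasi-split. Its big cell $V^-\times T\times V^+$
is an open neighbourhood of $1$, and the unipotent groups $V^\pm$ are affine
spaces over $K$. Take $U=V^-\times R\times V^+$.
\end{proof}

Normal $p$-subgroups cause no difficulty, by the following standard form of
Artin--Schreier theory. Let $\mathcal M$ be a locally constant \'etale sheaf of
finite $\FF_p$-vector spaces on a scheme $U$ of characteristic $p$. By descent,
$\mathcal M\otimes_{\FF_p}\mathcal O_U$ is a vector bundle. Denote its total
space by $V$. The map $x\mapsto x-x^p$ on $\mathcal O_U$ induces a finite
\'etale $U$-endomorphism $\wp$ of $V$, and there is an exact sequence of
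\'etale sheaves
\begin{equation}\label{eq3}
0\longrightarrow\mathcal M\longrightarrow V
\stackrel{\wp}{\longrightarrow}V\longrightarrow0 .
\end{equation}
For affine $U$ it follows that $H^1(U,\mathcal M)=V(U)/\wp V(U)$ and
$H^2(U,\mathcal M)=0$.

\begin{lemma}\label{l3.5}
Let $P\subset N$ be normal subgroups of $G$, with $P$ a $p$-group. Let $E$ be a
$G$-torsor over $K$. If $E/P$ lifts along $N/P$, then $E$ lifts along $N$.
\end{lemma}

\begin{proof}
By induction on $|P|$ we may assume that $P$ is elementary abelian. Let
$\overline\Psi:\pi_1(U)\to G/P$ and $u\in U(K)$ define a lift of $E/P$. Through
$\overline\Psi$ the group $P$ becomes a locally constant sheaf $\mathcal M$ on
$U$. Shrinking $U$ around $u$ does not change the geometric monodromy group. So
we may assume that $U$ is affine and that the bundle $V$ of \eqref{eq3} is
trivial. Then $V$ is open in an affine space.

The group $H^2(\pi_1(U),P)$ injects into $H^2(U,\mathcal M)=0$. Hence
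$\overline\Psi$ lifts to a homomorphism $\Psi_0:\pi_1(U)\to G$. We may
represent $E$ by a homomorphism $\psi$ which agrees modulo $P$ with the
restriction of $\Psi_0$ to $u$. The two then differ by a cocycle, whose class
in $H^1(K,\mathcal M_u)$ is that of the torsor $\wp^{-1}(w)$ for some
$w\in V_u(K)$.

Let $c$ be a cocycle of $\pi_1(V)$ representing the $\mathcal M$-torsor
$\wp:V\to V$. Pull $\Psi_0$ back to $\pi_1(V)$ and put $\Psi=c\cdot\Psi_0$.
This is a homomorphism, and its restriction to $w$ is conjugate to $\psi$. Its
geometric monodromy group has image $N/P$ in $G/P$. It also contains $P$.
Indeed, on a geometric fibre of $V\to U$ the map $\Psi_0$ is trivial, while
$\wp$ is a connected covering with group $P$. So this monodromy group is $N$.
\end{proof}

\section{A lifting theorem}

\begin{theorem}\label{t4.1}
Let $P\subset N$ be normal subgroups of a finite group $G$, with $P$ a
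$p$-group. Suppose that $(G/P,N/P)$ has a Lang presentation. Let $K$ be any
field of characteristic $p$ and $E$ any $G$-torsor over $K$. Then there is a
$G$-torsor over a neighbourhood of $0$ in $\Af^1_K$ whose fibre at $0$ is $E$
and whose geometric monodromy group is $N$.
\end{theorem}

\begin{proof}
By Lemmas \ref{l3.2} and \ref{l3.5}, we may assume that $P=1$, and it is enough
to show that $E$ lifts along $N$. Let $\psi:\Gamma_K\to G$ represent $E$.

\medskip
Step 1. The torsor \eqref{eq1} is $G$-equivariant, so we may extend scalars to
$K$ and twist it by $\psi$. The result is a right torsor
\[
\lambda_\psi:\overline H_\psi\longrightarrow H_\psi
\]
under the finite \'etale group scheme $N_\psi$. Since $G$ acts by group
automorphisms, $H_\psi$ and $\overline H_\psi$ are connected reductive groups
over $K$. The fibre of $\lambda_\psi$ above $1$ contains the rational point
$1$, so it is the trivial torsor.

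\medskip
Step 2. By Definition \ref{d2.2}(iv), $N_\psi$ is a subgroup of the inner twist
$G_\psi$. The latter is the automorphism group scheme of the $G$-torsor $E$.
Thus $N_\psi$ acts on $E$ from the left, and we may form the contracted product
\[
Y=\overline H_\psi\times^{N_\psi}E\longrightarrow H_\psi .
\]
This is a $G$-torsor, and its fibre above $1$ is $E$ by Step 1. Over $K^s$ it
becomes $\overline H\times^NG$. As $\overline H$ is geometrically connected,
the geometric monodromy group of $Y$ is $N$.

\medskip
Step 3. Choose $f:U\to H_\psi$ and $u$ as in Lemma \ref{l3.4}. The fibre of
$f^*Y$ at $u$ is $E$. Since $K^s(U)$ is a regular extension of $K^s(H)$, the
ring $K^s(U)\otimes_{K^s(H)}K^s(\overline H)$ is a field. So the pull-back of
$\lambda_\psi$ to $U$ is still geometrically connected, and $f^*Y$ has
geometric monodromy group $N$.
\end{proof}

\section{Applications}

We begin with Conjecture \ref{c1.1}.

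\begin{theorem}\label{t5.1}
Let $K$ be a field of characteristic $p$, and let $q$ be a power of $p$. Let
$G$ be one of the following groups:

{\rm (i)} a group in $\Lie(p)$, or a perfect central extension of one;

{\rm (ii)} a group such that $G/O_p(G)$ is a direct product of groups in
$\Lie(p)$;

{\rm (iii)} $H(\FF_q)$, for a connected linear algebraic group $H$ over
$\FF_q$;

{\rm (iv)} $H(R)$, for a reductive group scheme $H$ with connected fibres over
a finite local ring $R$ with residue field $\FF_q$.

\noindent
Then every $G$-Galois algebra over $K$ is the specialization at $0$ of a
regular $G$-Galois extension of $K(t)$.
\end{theorem}

\begin{proof}
In each case there is a normal $p$-subgroup $P$ such that $(G/P,G/P)$ has a
Lang presentation. For (i) use Theorem \ref{t2.4}(ii) and Example \ref{e2.6}.
For (ii) use Lemma \ref{l2.5}. In (iii), Theorem \ref{t2.1} shows that $G$ maps
onto the group of $\FF_q$-points of the reductive quotient of $H$. In (iv),
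$G$ maps onto $H(\FF_q)$ by smoothness. In both cases the kernel is a
$p$-group, and Example \ref{e2.3} applies.

Now apply Theorem \ref{t4.1} with $N=G$. The torsor obtained is geometrically
connected, so its function field is a regular $G$-Galois extension of $K(t)$.
\end{proof}

Next we turn to Conjecture \ref{c1.3}. Here also one fibre may be prescribed.

\begin{theorem}\label{t5.2}
Consider an embedding problem over a field $K$ of characteristic $p$, with
kernel $N$. Assume that $N/O_p(N)$ is a direct product of groups in $\Lie(p)$.
Then every weak solution is the specialization at $0$ of a regular solution. In
particular, if the problem is split, it has a regular solution.
\end{theorem}

\begin{proof}
Put $P=O_p(N)$, a normal subgroup of $G$. Conjugation gives a homomorphism
$G/P\to\Aut(N/P)$. Hence $(G/P,N/P)$ has a Lang presentation by Lemma
\ref{l2.5}.

Let $\psi$ be a weak solution. Theorem \ref{t4.1} provides a neighbourhood $U$
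of $0$ in $\Af^1_K$ and a homomorphism $\Psi:\pi_1(U)\to G$. The point $0$
gives a decomposition $\pi_1(U)=\pi_1(U_{K^s})\rtimes\Gamma_K$. The map $\Psi$
sends the first factor onto $N$, and after a conjugation it equals $\psi$ on
the second. It follows that $\pi\Psi$ is the composite of
$\pi_1(U)\to\Gamma_K$ with $\varphi$, and that $\Psi$ is surjective.

Let $M$ be the $G$-Galois extension of $K(t)$ defined by $\Psi$. Then
$M^N=L(t)$, and the restriction map to $\Gal(L/K)$ is $\pi$. Since
$[MK^s:K^s(t)]=|N|=[M:L(t)]$, the field $M$ is regular over $L$.
\end{proof}

Fried and V\"olklein conjectured that all embedding problems over a Hilbertian
field with projective absolute Galois group are properly solvable \cite{FV}.
We obtain the following case.

\begin{coro}\label{c5.3}
Let $K$ be a Hilbertian field of characteristic $p$ such that $\Gamma_K$ is
projective. An embedding problem over $K$ has a proper solution if all
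non-abelian composition factors of its kernel lie in $\Lie(p)$.
\end{coro}

\begin{proof}
By induction we may assume that $N$ is a minimal normal subgroup of $G$.
Projectivity gives a weak solution $\psi$. If $N$ is not abelian, specialize
the regular solution of Theorem \ref{t5.2} by Hilbert's irreducibility theorem.
If $N$ is abelian, put $Q'=\psi(\Gamma_K)$. The split problem
$N\rtimes Q'\to Q'$ has a proper solution by \cite[Proposition 16.4.5]{FJ}.
Compose this solution with the surjection $N\rtimes Q'\to G$.
\end{proof}

\section{Global fields}

In this section $K$ is a global field of characteristic $p$ and $\Sigma$ is a
finite set of places of $K$. For each place $v$ we fix an embedding
$\Gamma_{K_v}\subset\Gamma_K$. As in Harari's work \cite{Hi}, the Grunwald
problem will be treated as a question of weak approximation. We need the
following known results.

\begin{theorem}\label{t6.1}
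Let $H$ be a semisimple simply connected group over $K$, and $C$ a finite
central subgroup scheme of order prime to $p$.

{\rm (i) (Harder \cite{Ha}; Bruhat and Tits \cite{BT})} Over $K$ and over each
$K_v$, every torsor under a semisimple simply connected group is trivial.

{\rm (ii) (a consequence of strong approximation \cite{Pr})} $H(K)$ is dense in
$\prod_{v\in\Sigma}H(K_v)$.

{\rm (iii) (see \cite{Th})} The boundary map $H^1(K,H/C)\to H^2(K,C)$ is
surjective.

{\rm (iv) (Poitou and Tate; see \cite[Chapters VIII and IX]{NSW})}
$H^3(K,C)=0$, and the map $H^2(K,C)\to\prod_{v\in\Sigma}H^2(K_v,C)$ is
surjective.
\end{theorem}

By (i), applied to all inner forms of $H$, the boundary map
$H^1(K_v,H/C)\to H^2(K_v,C)$ is injective. Together with (iii) and (iv), this
shows that the map
\begin{equation}\label{eq4}
H^1(K,H/C)\longrightarrow\prod_{v\in\Sigma}H^1(K_v,H/C)
\end{equation}
is surjective.

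\begin{lemma}\label{l6.2}
Let $N$ be a normal subgroup of $G$. Suppose either that $N$ is an elementary
abelian $p$-group, or that $(G,N)$ has a Lang presentation with $H$ semisimple
and simply connected. Then for every homomorphism $\psi:\Gamma_K\to G$ the map
\[
H^1(K,N_\psi)\longrightarrow\prod_{v\in\Sigma}H^1(K_v,N_\psi)
\]
is surjective.
\end{lemma}

\begin{proof}
In the first case \eqref{eq3} gives $H^1(K_v,N_\psi)=V(K_v)/\wp V(K_v)$ for a
$K$-vector space $V$. The subgroup $\wp V(K_v)$ is open because $\wp$ is
\'etale, and $V(K)$ is dense in $\prod_{v\in\Sigma}V(K_v)$. This proves the
assertion.

In the second case, twist the presentation by $\psi$ and omit $\psi$ from the
notation. Thus $\lambda:\overline H\to H$ is a torsor under the $K$-group
scheme $N\subset\overline H$. For $v\in\Sigma$ let $\xi_v$ be a cocycle of
$\Gamma_{K_v}$ in $N$. By \eqref{eq4} there is a cocycle $\eta$ of $\Gamma_K$
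in $\overline H$ whose restriction to each $v\in\Sigma$ is cohomologous to
$\xi_v$ in $\overline H$.

Let $\overline H$ act on itself by left multiplication, and on the variety $H$
by
\[
(yC)*x=y\,x\,F(y)^{-1}.
\]
The map $\lambda$ is equivariant for these actions, and the first action
commutes with the right action of $N$. Twisting by $\eta$, we obtain an
$N$-torsor $\lambda':X'\to X$ over $K$.

Over $K_v$ this torsor is isomorphic to the twist of $\lambda$ by $\xi_v$. The
point $1\in H$ is fixed by $N$ for the action $*$. So it gives a point
$x_v\in X(K_v)$, and the fibre of $\lambda'$ above $x_v$ is the torsor defined
by $\xi_v$. By the inverse function theorem, the fibres above all points of
$X(K_v)$ near $x_v$ have the same class.

Finally, the identity $(yC)*(gx)=(ygy^{-1})\cdot((yC)*x)$ shows that left
multiplication makes $X$ a torsor under the inner twist of $H$ by $\eta$. This
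group is simply connected. By Theorem \ref{t6.1}(i) and (ii), there is a point
$x\in X(K)$ as close as we wish to all the $x_v$. The fibre of $\lambda'$ above
$x$ is the required torsor.
\end{proof}

The extension $\Aut(N)\to\Out(N)$ need not split. Over a global field, however,
this creates no obstruction.

\begin{lemma}\label{l6.3}
Let $N$ be a direct product of groups in $\Lie(p)$. Every homomorphism
$\rho:\Gamma_K\to\Out(N)$ lifts to a homomorphism $\Gamma_K\to\Aut(N)$.
\end{lemma}

\begin{proof}
Step 1. Take $H$, $F$, $Z$ and $\Phi$ as in Lemma \ref{l2.5}. For $z\in Z$ put
$\varepsilon(z)=zF(z)^{-1}$, and let $Z'=\varepsilon(Z)$ and $D=Z/Z'$. If $aZ$
is fixed by $F$, then $aF(a)^{-1}\in Z$. Its class in $D$ depends only on $aZ$.
We obtain a $\Phi$-equivariant homomorphism
\[
\delta:(H/Z)^F\longrightarrow D .
\]
It is surjective by Theorem \ref{t2.1}, and its kernel is $H^F/Z^F=N$. Hence
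$\Out(N)=D\rtimes\Phi$ by \eqref{eq2}.

For $\alpha\in\Gamma_K$ write $\rho(\alpha)=c_\alpha\,\chi(\alpha)$ with
$c_\alpha\in D$ and $\chi(\alpha)\in\Phi$. Then $\chi$ is a homomorphism.
Replace $H$ by its twist $H_\chi$ over $K$. Now $\Gamma_K$ acts on $(H/Z)^F$
and on $D$ through $\chi$, it commutes with $F$, and $c$ is a cocycle. It
suffices to find a cocycle $\overline a$ in $(H/Z)^F$ with
$\delta(\overline a_\alpha)=c_\alpha$, for then
$\alpha\mapsto\overline a_\alpha\,\chi(\alpha)$ is a lift of $\rho$.

\medskip
Step 2. For a cochain $h$ with values in $H(K^s)$, write
$dh(\alpha,\beta)=h_\alpha\,\alpha(h_\beta)\,h_{\alpha\beta}^{-1}$. Lift $c$ to
a cochain $z$ with values in $Z$. Then $dz$ is a $2$-cocycle in $Z'$. Since
$H^3(K,Z^F)=0$, the map $\varepsilon:H^2(K,Z)\to H^2(K,Z')$ is surjective.
Choose a class in $H^2(K,Z)$ which maps to the class of $dz$. By Theorem
\ref{t6.1}(iii), it is represented by $b=dh$, where $h$ is a cochain in
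$H(K^s)$ whose image in $H/Z$ is a cocycle. After multiplying $z$ by a cochain
with values in $Z'$, we have
\[
dz=b\,F(b)^{-1}.
\]

\medskip
Step 3. Put $h'_\alpha=F(h_\alpha)z_\alpha$. Then $dh'=F(b)\,dz=b=dh$. As $b$
is central, it follows that $h'_\alpha h_\alpha^{-1}$ is a cocycle for the
twisted Galois action $g\mapsto h_\alpha\,\alpha(g)\,h_\alpha^{-1}$ on
$H(K^s)$. This action defines an inner form of $H$, which is simply connected.
By Theorem \ref{t6.1}(i) the cocycle is a coboundary. Thus there is
$g\in H(K^s)$ with
\[
F(h_\alpha)z_\alpha=g^{-1}h_\alpha\,\alpha(g)\qquad\mbox{for all }\alpha .
\]
The map $x\mapsto xF(x)^{-1}$ is \'etale and surjective, so $g=xF(x)^{-1}$ for
some $x\in H(K^s)$. Put $a_\alpha=x^{-1}h_\alpha\,\alpha(x)$. The last equation
becomes
\[
F(a_\alpha)z_\alpha=a_\alpha .
\]
Therefore $\overline a_\alpha=a_\alpha Z$ is a cocycle with values in
$(H/Z)^F$, and $\delta(\overline a_\alpha)=c_\alpha$.
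\end{proof}

\begin{theorem}\label{t6.4}
Let $K$ be a global field of characteristic $p$. Let $\pi:G\to Q$ and
$\varphi:\Gamma_K\to Q$ be an embedding problem with kernel $N$. Assume that
each composition factor of $N$ lies in $\Lie(p)$ or has order $p$. Let $\Sigma$
be a finite, possibly empty, set of places. For $v\in\Sigma$ let
$\psi_v:\Gamma_{K_v}\to G$ be a homomorphism with
$\pi\psi_v=\varphi|_{\Gamma_{K_v}}$. Then there is a proper solution $\psi$
whose restriction to $\Gamma_{K_v}$ is conjugate to $\psi_v$ under $N$, for
every $v\in\Sigma$.
\end{theorem}

\begin{proof}
Step 1. We first find a lift $\psi$ of $\varphi$ with the given local
behaviour. In this step neither $\varphi$ nor $\psi$ is required to be
surjective. We use induction on $|N|$, the case $N=1$ being trivial.

Suppose that $N$ is a minimal normal subgroup of $G$. If it is abelian, it is
an elementary abelian $p$-group. Then $\varphi$ has a lift, because
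$H^2(K,N)=0$ by \eqref{eq3}. Otherwise $N$ is a power of a group in $\Lie(p)$.
Its centre is trivial, so $G=Q\times_{\Out(N)}\Aut(N)$, and $\varphi$ has a
lift by Lemma \ref{l6.3}.

In either case let $\psi_0$ be a lift. The map
$\psi\mapsto\psi\cdot\psi_0^{-1}$ identifies the $N$-conjugacy classes of lifts
with $H^1(K,N_{\psi_0})$, and likewise over each $K_v$. The assertion now
follows from Lemmas \ref{l2.5} and \ref{l6.2}.

In general let $N_1\subset N$ be a minimal normal subgroup of $G$. By
induction, $\varphi$ has a lift $\overline\psi$ to $G/N_1$ whose restriction to
each $v\in\Sigma$ is conjugate under $N/N_1$ to $\psi_v$ modulo $N_1$. After
conjugating $\psi_v$ by an element of $N$, we may assume that it lifts this
restriction. Apply the minimal case to $G\to G/N_1$ and $\overline\psi$.

\medskip
Step 2. Infinitely many places of $K$ split completely in $L$. For each
$n\in N$ choose such a place $v_n\notin\Sigma$, all of them distinct. Let
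$\psi_{v_n}$ be the unramified homomorphism which sends the Frobenius element
to $n$. Apply Step 1 with these places added to $\Sigma$. Then
$\psi(\Gamma_K)\cap N$ meets every conjugacy class of $N$. By Jordan's lemma no
proper subgroup of a finite group has this property. Hence
$N\subset\psi(\Gamma_K)$. Since $\varphi$ is surjective, so is $\psi$.
\end{proof}

\begin{coro}\label{c6.5}
Let $G$ be a finite group with a normal subgroup $N$, each of whose composition
factors lies in $\Lie(p)$ or has order $p$.

{\rm (i)} Suppose that $G/N$ is trivial or is a perfect central extension of a
group in $\Lie(p)$. Given homomorphisms $\psi_v:\Gamma_{K_v}\to G$ for
$v\in\Sigma$, there is a surjection $\psi:\Gamma_K\to G$ whose restriction to
each $v\in\Sigma$ is conjugate to $\psi_v$.

{\rm (ii)} Under the same assumption, Conjecture \ref{c1.1} holds for $G$ over
every finite field of characteristic $p$. In particular, $G$ is the Galois
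group of a regular extension of $\FF_p(t)$.

{\rm (iii)} If $G/N$ is solvable, then $G$ is a Galois group over $K$.
\end{coro}

\begin{proof}
(i) If $G=N$, this is Theorem \ref{t6.4} with $Q=1$. Otherwise enlarge $N$ to
the inverse image of $O_p(G/N)$. By Theorem \ref{t2.4}(ii), the group $Q=G/N$
is then as in Example \ref{e2.6}. Apply Lemma \ref{l6.2} to the pair $(Q,Q)$
and the trivial homomorphism, adding places as in Step 2 above. We obtain a
surjection $\varphi:\Gamma_K\to Q$ whose restrictions are conjugate to the
images of the $\psi_v$. Conjugate each $\psi_v$ so that it lifts
$\varphi|_{\Gamma_{K_v}}$, and apply Theorem \ref{t6.4}.

(ii) Apply (i) to $K=\FF_q(t)$. At $t=0$ prescribe the unramified homomorphism
defined by the given Galois algebra over $\FF_q$. At $t=1$ prescribe the
trivial homomorphism. The extension obtained has a place of degree one, so it
is regular.

(iii) By Shafarevich's theorem for global fields \cite[Theorem 9.6.1]{NSW},
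$G/N$ is a Galois group over $K$. Apply Theorem \ref{t6.4} with $\Sigma$ empty.
\end{proof}

\end{document}
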